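\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\br}[2]{\langle #1,#2\rangle}

\title{Conformal invariance of dimer heights on double graphs:\\ a necessary and sufficient condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A double graph is the superposition of a planar graph and its dual. We study perfect matchings on double graphs with arbitrary conductances, assuming only a uniform crossing estimate for the random walk. We prove that the height function has a scaling limit if and only if the walk has one, and that each limit determines the other. In particular, convergence of the walk to Brownian motion, which is known to suffice for conformal invariance of the heights, is also necessary. If the third and fourth cumulants of the limiting height vanish in a single domain, then the limit is $1/\sqrt\pi$ times the Gaussian free field of some conformal structure.
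\end{abstract}

\section{Introduction}

Two predictions guide the study of critical planar lattice models. The scaling limit should be conformally invariant, and it should be shared by a large class of lattices. Most theorems on these predictions give conditions under which a particular limit appears. To describe a universality class one also needs the converse, that lattices outside the class produce other limits.

We give such a description for the height function of the dimer model on double graphs. Kenyon \cite{K00,K01} proved that on the square grid the heights converge to the Gaussian free field (GFF). This was extended to isoradial graphs by de Tili\`ere \cite{dT} in the whole plane and by Li \cite{Li} in bounded domains. Berestycki, Laslier and Ray \cite{BLR} then replaced isoradiality by two main hypotheses on the random walk: it converges to Brownian motion, and it crosses rectangles with uniformly positive probability.

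The crossing estimate alone allows other limits. Near-critical weights give non-Gaussian heights \cite{Ch}, which Berestycki, Mason and Rey \cite{BMR} identified with a sine-Gordon field under a convexity condition on the weights. Discrete complex analysis on irregular graphs is developed in \cite{CLR,BCLR}, and \cite{BCLR} finds the limits of harmonic functions on uniformly elliptic Tutte embeddings. These works pass from the graph to the limit. They leave open whether Brownian motion is needed for the GFF, and whether two different limiting walks can give the same height field. They also leave open whether a Gaussian limit can have another variance, as it does for interacting dimers \cite{GMT}.

In this paper we answer these questions. We consider planar networks $\cG_\delta$ of mesh $\delta\to0$ which satisfy the crossing estimate of \cite{BLR}, stated below as Assumption \ref{cross}. Nothing else is assumed about the conductances, degrees or angles.

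\begin{theorem}\label{main}
Every subsequence has a further subsequence along which the walks converge. If the walks converge, then all height correlations converge, in every domain and for every root. For two sequences of networks whose walks converge, the following are equivalent:
\begin{enumerate}
\item[(i)] the limits of the walks are the same;
\item[(ii)] the limits of all height correlations are the same, in every domain and for every root;
\item[(iii)] in every disc and for every root, the two limiting height covariances are proportional.
\end{enumerate}
In particular, the heights converge for all domains and roots if and only if the walks converge.
\end{theorem}

\begin{theorem}\label{conf}
The following are equivalent:
\begin{enumerate}
\item[(i)] the walks converge to Brownian motion;
\item[(ii)] in every domain and for every root, the heights converge to $1/\sqrt\pi$ times the GFF;
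\item[(iii)] in every disc and for every root the height covariance converges, and the limit is unchanged when the two points and the root are rotated about the centre of the disc.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{gauss}
Suppose that the walks converge, and fix one domain $\Omega$ and one root.
\begin{enumerate}
\item[(a)] The limiting height cumulants of orders $2$, $3$ and $4$ determine the limiting exit law of the walk from $\Omega$, for every starting point.
\item[(b)] The limiting cumulants of orders $3$ and $4$ vanish if and only if there is a homeomorphism $\varphi:\overline\Omega\to\overline{\mathbb D}$ which carries the limit of the walks to Brownian motion. In that case the heights converge to $1/\sqrt\pi$ times the pullback by $\varphi$ of the GFF in the unit disc $\mathbb D$.
\item[(c)] If the heights converge to $\lambda\ge0$ times the GFF in $\Omega$, then $\lambda=1/\sqrt\pi$, and the walks in $\Omega$ converge to Brownian motion.
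\end{enumerate}
\end{theorem}

Here a domain is a bounded region with smooth Jordan boundary, and the root is the boundary point at which a vertex of the double graph is removed. Walks are considered up to time change. Convergence of heights means convergence of their correlations at distinct points. The heights are centred, so their mean, from which exit laws could be read off directly, is not part of the data.

The implication (i)$\Rightarrow$(ii) of Theorem \ref{conf} is essentially the theorem of \cite{BLR}, which also gives convergence in law and covers directed graphs and rough domains. The new results are the converse statements and the treatment of all non-Brownian limits. Our networks are reversible, and we do not remove the crossing assumption.

The main idea is to move the points of a height correlation to the boundary. There the inverse Kasteleyn matrix, which has several components in the bulk, reduces to one scalar kernel $k(p,q)$, and this kernel has the sign of $p-q$. A cumulant is a sum over cycles, and the sign lets us separate a cycle from its reverse. Keeping one point in the bulk, we then recover harmonic measure. The algebra of short cycles is borrowed from the problem of recovering a matrix from its principal minors \cite{Lo,Ma}. Since the limiting walk need not solve a uniformly elliptic equation, all our estimates are phrased in terms of effective conductances.

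\section{Background}

\subsection{Double graphs}

A network is a connected, locally finite graph embedded in the plane, with a conductance $c_e>0$ on each edge. The networks $\cG_\delta$ are indexed by a sequence $\delta\to0$, and their faces have diameter at most $\delta$.

Let $\Omega$ be a domain with root $\rho\in\partial\Omega$. Keep the vertices in $\Omega$, and follow each edge from such a vertex until it ends or first meets $\partial\Omega$. Identify all these boundary points to one vertex $\partial$. This gives a connected planar network $\cG_{\Omega,\delta}$, in which cut edges keep their conductances. Choose a face $f_0$ incident to $\partial$ which tends to $\rho$.

The double graph $\cG^D_{\Omega,\delta}$ has a white vertex for each edge of $\cG_{\Omega,\delta}$. It has a black vertex for each vertex other than $\partial$ and for each face other than $f_0$. Adjacency is given by incidence. For an isoradial graph this is the double graph of \cite{Li}, with $\cG_{\Omega,\delta}$ in the role of the interior dual graph.

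\subsection{Dimer model}

Give weight $c_e$ to the edges of $\cG^D_{\Omega,\delta}$ which join $e$ to a vertex, and weight $1$ to those which join $e$ to a face. Perfect matchings exist by Temperley's bijection \cite{KPW}. We choose one with probability proportional to the product of its weights. For $c_e=\tan\theta_e$ on an isoradial graph, this is the critical dimer model.

Orient each edge $e$ from $e^-$ to $e^+$, with faces $e^L$ and $e^R$ on its left and right. For a function $v$ on vertices and a function $v^*$ on faces, put
\[
dv(e)=v(e^+)-v(e^-),\qquad dv^*(e)=v^*(e^L)-v^*(e^R).
\]
Define $K(v,v^*)=c\,dv-dv^*$, where $v(\partial)=v^*(f_0)=0$. The bounded faces of the double graph are quadrilaterals, and the alternating product of $K$ around each is negative. So $K$ is a Kasteleyn matrix, and the dimers form a determinantal process \cite{K97}. For $k\ge2$ distinct dimers $e_ib_i$, the joint cumulant of their indicators is therefore
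\begin{equation}\label{cum}
(-1)^{k-1}\sum_\pi\prod_{i=1}^kK(e_i,b_i)K^{-1}(b_i,e_{\pi(i)}).
\end{equation}
Here and below, a sum over $\pi$ runs over the cyclic permutations.

\subsection{Height function}

The faces of the double graph are the corners $(x,f)$ of $\cG_{\Omega,\delta}$, where $x$ is a vertex and $f$ is an incident face. The corners at $\partial$ and at $f_0$ form the outer face. A step between adjacent corners either moves $x$ along an edge of $f$, or moves $f$ across an edge at $x$.

The height $h_\delta$ is zero on the outer face. A step across an edge $eb$ of the double graph changes it by $\pm(\mathbb I(eb)-\mathbb P(eb))$. Here $\mathbb I(eb)$ indicates that the edge is in the matching, and the sign is $+$ if the white vertex is on the left. Thus $\mathbb Eh_\delta=0$.

We say that the heights converge if $\mathbb E\prod_jh_\delta(z_{j,\delta})$ converges whenever the corners $z_{j,\delta}$ tend to distinct points $z_j\in\Omega$. The limiting joint cumulants are denoted by $\kappa(z_1,\dots,z_k)$.

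\subsection{Harmonic functions}\label{harm}

The random walk leaves a vertex along an edge chosen in proportion to its conductance. We say that the walks converge if, in every disc, the discrete harmonic extension of every continuous boundary function converges uniformly. They converge to Brownian motion if the limits are the classical harmonic extensions. By concatenating exits from small discs, this is the usual convergence up to time change.

Let $\cE(u,v)=\sum_ec_e\,du\,dv$, and let $\cE(u;A)$ be the part of $\cE(u,u)$ carried by edges meeting $A$. The Green's function vanishes at $\partial$ and satisfies $\cE(G_\delta(\cdot,x),v)=v(x)$ whenever $v(\partial)=0$.

A \emph{pair} on a simply connected region is a couple $U=(u,u^*)$ with $du^*=c\,du$. Then $u$ is harmonic, and its conjugate $u^*$ is harmonic on the dual network. Both obey the maximum principle. If the region meets $\partial\Omega$, we require $u=0$ there, and $u^*$ then has the Neumann boundary condition. We write $\|U\|=\sup|u|+\sup|u^*|$.

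Two pairs $V=(v,v^*)$ and $U=(u,u^*)$ have a \emph{primitive} $\Phi=\br VU$ on the corners, defined by
\[
\Phi(x',f)-\Phi(x,f)=v^*(f)\big(u(x')-u(x)\big),\qquad
\Phi(x,f')-\Phi(x,f)=v(x)\big(u^*(f')-u^*(f)\big).
\]
It is well defined because the increments around an edge sum to $\pm(dv\,du^*-dv^*du)=0$. This is the closed form attached to two t-holomorphic functions in \cite{CLR}. When the region meets $\partial\Omega$ in an arc, we take $\Phi=0$ on that arc. Comparing increments gives
\begin{equation}\label{prod}
\br VU+\br UV=v^*u+vu^*.
\end{equation}

The identities $K^{-1}K=KK^{-1}=I$ have the following meaning. Each row $K^{-1}(b,\cdot)$ is the gradient of a function $u_b$ vanishing at $\partial$. If $b$ is a vertex, then $u_b=G_\delta(\cdot,b)$. If $b$ is a face, then $u_b=:F_\delta(\cdot,b)$ is harmonic apart from a unit jump across a dual path from $b$ to $f_0$, called its cut. For a face $b$ touching $\partial\Omega$, the function $-u_b$ is the probability of exiting through the anticlockwise arc from $f_0$ to $b$. For fixed $y$, the couple $(G_\delta(y,\cdot),F_\delta(y,\cdot))$ is a pair away from a path joining $y$ to $\partial$, and $F_\delta(y,f_0)=0$.

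Finally, let $I$ and $J$ be boundary arcs with four distinct endpoints. Let $N(I,J)$ be the increment, between the endpoints of $J$, of the conjugate of the harmonic measure of $I$. This conjugate is the potential of a unit current between the endpoints of $I$ in the dual network. Hence reciprocity gives
\begin{equation}\label{recip}
N(I,J)=N(J,I).
\end{equation}

\subsection{Gaussian free field}

Let $G^\circ_\Omega$ be the classical Dirichlet Green's function, with singularity $-\frac1{2\pi}\log|z-w|$. The GFF in $\Omega$ is the centred Gaussian field with covariance $G^\circ_\Omega$. So the heights converge to $\lambda$ times the GFF when $\kappa(z,w)=\lambda^2G^\circ_\Omega(z,w)$ and all higher cumulants vanish.

\section{Convergence of discrete holomorphic observables}

In this section we show that the inverse Kasteleyn matrix, and the primitives built from it, have limits which depend only on the limit of the walks.

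\subsection{Discrete approximation}

\begin{assumption}\label{cross}
There is $c_0>0$ with the following property. Let $r\ge\delta$, and consider a horizontal or vertical rectangle of size $3r\times r$, with the balls of radius $r/4$ at the centres of its two end squares. From any vertex in either ball, the walk on $\cG_\delta$ hits the other ball before leaving the rectangle with probability at least $c_0$.
\end{assumption}

We assume this throughout. The parameter $\delta$ may be enlarged, provided that it tends to $0$. By concatenation, the walk stays close to any prescribed polygonal curve with probability bounded below, uniformly under scaling of the curve and the tolerance. We call this the \emph{tube estimate}. It implies that the faces of $\cG_{\Omega,\delta}$ shrink to points.

Radii are fixed while $\delta\to0$. Each discrete estimate below holds for all sufficiently small $\delta$, uniformly in the functions involved. The positive constants $c,C,L,\alpha$ may change from line to line, but do not depend on $\delta$ or on the radii.

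A ball $B=B(z,r)$ is \emph{interior} if $LB\subset\Omega$. It is a \emph{boundary ball} if $z\in\partial\Omega$ and $r$ is small. Harmonic functions on a boundary ball are understood to be defined on its part in $\Omega$ and to vanish on $\partial\Omega$. For $p\in\partial\Omega$, let $w_{p,r}$ be the point at distance $r$ along the inner normal.

\begin{lemma}\label{harnack}
(i) Let $u\ge0$ be harmonic in $4B$. Then $\max_Bu\le C\min_Bu$ if $B$ is interior, and $\max_Bu\le Cu(w_{p,r})$ if $B=B(p,r)$ is a boundary ball.

(ii) For harmonic $u$ we have $\osc_{B(z,r)}u\le C(r/R)^\alpha\osc_{B(z,R)}u$, both in interior and in boundary balls. A walk started at distance $R$ from $p\in\partial\Omega$ hits $B(p,r)$ before $\partial\Omega$ with probability at most $C(r/R)^\alpha$.
\end{lemma}

\begin{proof}
By the maximum principle, a point where $u$ is maximal in $B$ is joined to $\partial(4B)$ by a path on which $u$ is at least as large. In the interior case the walk makes a circuit, and so hits this path, with probability at least $c$.

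In the boundary case, send the walk from $w_{p,2r}$ to $\partial\Omega$ along the circle of radius $2r$, either clockwise or anticlockwise. A trajectory of each kind together form a crosscut, which the path must meet. So one of the two events forces the walk to hit the path. This proves (i). Part (ii) follows by iteration over dyadic annuli.
\end{proof}

By (ii) and a diagonal argument over rational discs, every subsequence has a further subsequence along which the walks converge. \emph{From now on we assume that they converge.}

Call a continuous function \emph{$\cH$-harmonic} if it is locally a uniform limit of discrete harmonic functions. Equivalently, it has the mean value property for the limiting exit laws of small discs. These functions obey the strong maximum principle, are closed under locally uniform limits, and satisfy Lemma \ref{harnack} at all scales. In a finitely connected region without punctures, solutions of the discrete Dirichlet problem converge to the unique $\cH$-harmonic solution.

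\subsection{Dirichlet boundary conditions}

\begin{lemma}\label{ratio}
(i) If $B$ is a boundary ball and $u_1,u_2>0$ are $\cH$-harmonic in $LB$, then $u_1/u_2$ varies by a factor at most $C$ on $B$.

(ii) Let $B(z,R)$ be an interior or boundary ball, and let $2r\le R$. Let $u_1$ and $u_2>0$ be $\cH$-harmonic outside $B(z,r)$ and vanish on $\partial\Omega\setminus B(z,r)$. Then
\[
\osc_{\Omega\setminus B(z,R)}(u_1/u_2)\le C(r/R)^\alpha\osc_{\Omega\setminus B(z,2r)}(u_1/u_2).
\]
If $u_1>0$, the ratio varies by a factor at most $C$ outside $B(z,2r)$. For interior balls, (ii) also holds for discrete harmonic functions.
\end{lemma}

\begin{proof}
For (i) we use the box argument of \cite{BB}. Flatten the boundary and rescale. Let $\omega_t$ and $\omega_s$ be the harmonic measures of the top and of the two sides of $(-2,2)\times(0,1)$. By Lemma \ref{harnack},
\[
c\,\omega_t\le u_l/u_l(i)\le C(\omega_t+\omega_s),\qquad l=1,2.
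\]
So it suffices to bound $\omega_s/\omega_t$. For $j\ge2$, let $m_j$ be its maximum on
\[
A_j=[-1-1/j,\,1+1/j]\times[2^{-j-1},2^{-j}].
\]
On $A_{j+1}$ we have $\omega_t\ge C^{-j}$. From there, the sides of $(-1-1/j,1+1/j)\times(0,2^{-j-1})$ have harmonic measure at most $C\exp(-c2^j/j^2)$. Hence $m_{j+1}\le m_j+C^j\exp(-c2^j/j^2)$, and $m_j$ is bounded.

For (ii), Lemma \ref{harnack} and (i) show that a ratio of two positive functions varies by a bounded factor along a circle of radius $2s$, for $s\ge r$. By the maximum principle the same holds outside that circle. Let $m$ and $M$ be the extreme values of $u_1/u_2$ outside $B(z,s)$. Applying this to $(u_1-mu_2)/u_2$ and $(Mu_2-u_1)/u_2$, we see that the oscillation drops by a fixed factor when $s$ is doubled.
\end{proof}

Let $\sigma(B)$ be the effective conductance in $\cG_\delta$ between $B$ and the complement of $2B$. Multiplying all conductances by a constant does not change the dimer measure, so we take $\sigma(B(0,1))=1$.

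\begin{lemma}\label{energy}
(i) Balls whose radii are comparable, and whose distance is at most a constant times the radius, have comparable $\sigma$. If $B=B(w,r)$ is interior, $\dist(w,\partial\Omega)\le Cr$ and $y\notin4B$, then
\[
\sigma(B)\,G_\delta(y,w)\asymp\mathbb P_y(\text{the walk hits $B$ before $\partial\Omega$}).
\]

(ii) Let $u$ be harmonic in $8B$. Then $\cE(u;B)\le C\sigma(B)\sup_{4B}u^2$ in interior and boundary balls. In interior balls, $\sigma(B)(\osc_Bu)^2\le C\cE(u;8B)$.

(iii) If $B(z,R)$ is interior, $x,x'\in B(z,r)$ and $|y-z|\ge R\ge8r$, then
\[
\sigma(B(z,r))\,|G_\delta(y,x)-G_\delta(y,x')|\le C(r/R)^\alpha.
\]
\end{lemma}

\begin{proof}
Let $O\supset4B$ be a ball or a domain whose boundary is at distance at most $Cr$ from $B$, and let $G_O$ be its discrete Green's function. The probability of hitting $B$ before leaving $O$ is $G_O\nu$, where $\nu$ is the equilibrium measure of $B$. The mass of $\nu$ is comparable to $\sigma(B)$, because from outside $2B$ the walk leaves $O$ before returning to $B$ with probability at least $c$. Harnack's inequality now gives the second claim of (i). Taking for $O$ a ball which contains two given balls, we see that both values of $1/\sigma$ are comparable to the same value of $G_O$. This gives the first claim.

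For the first inequality of (ii), expand $\cE(u,\chi^2u)=0$, where $\chi$ is the capacitary potential between $B$ and the complement of $2B$, and use Cauchy--Schwarz.

For the second, take $O=4B$, and let $X_\tau$ be the exit point of the walk from $O$. Join the points of $B$ where $u$ is maximal and minimal to $\partial O$ by paths on which $u$ is at least as large, respectively as small. From any $x\in B$ the walk hits each path with probability at least $c$. Thus
\[
c(\osc_Bu)^2\le\mathbb E_x\big(u(X_\tau)-u(x)\big)^2=\sum_yG_O(x,y)\sum_{e\ni y}c_e\,du(e)^2.
\]
Integrate against $\nu$ and use $G_O\nu\le1$.

For (iii), let $\psi=G_\delta(\cdot,x)-G_\delta(\cdot,x')$, and let $M(s)$ be the maximum of $|\psi|$ outside $B(z,s)$. The total flux of $\psi$ into $\partial$ is zero. So zero lies between the extreme values of $\psi/G_\delta(\cdot,x)$ outside each such ball. Lemma \ref{ratio}(ii) and Harnack's inequality give $M(R)\le C(r/R)^\alpha M(8r)$.

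Choose $L$ so that $M(Lr)\le M(8r)/2$, and put $O=B(z,Lr)$. The function $\psi-G_O(\cdot,x)+G_O(\cdot,x')$ is harmonic in $O$. Hence $M(8r)\le C/\sigma(B(z,r))+M(Lr)$, and (iii) follows.
\end{proof}

By (i) and Lemma \ref{harnack}, $G_\delta$ is bounded away from the diagonal, and bounded below on compact subsets of $\Omega\times\Omega$. We pass to a subsequence along which it converges to a function $G$. Fix $z_0\in\Omega$ and put $g=G(z_0,\cdot)$.

Let $B=B(p,r)$ be a boundary ball. Apply (i) to a small ball around $w_{p,r}$, and use Lemma \ref{harnack}(ii). This gives the first of the estimates
\begin{equation}\label{bdry}
\sigma(B)\,g(w_{p,r})\le Cr^\alpha,\qquad \sup_{LB}|u|\le Cg(w_{p,r})\sup|u|.
\end{equation}
In the second, $u$ is any discrete harmonic function on a fixed boundary ball around $p$, and $r$ is small. To prove it, bound $|u|/\sup|u|$ by the probability of leaving that ball before hitting $\partial\Omega$. Then compare the limit of this probability with $g$, using Lemmas \ref{ratio}(i) and \ref{harnack}(i).

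\subsection{Neumann boundary conditions and primitives}

The next lemma is a discrete analogue of Wente's inequality \cite{We}. Its proof combines a length--area argument, as in \cite{GJN}, with the maximum principle that underlies the T-graphs of \cite{KS}.

\begin{lemma}\label{wente}
Let $B$ be an interior or boundary ball, let $U$ and $V$ be pairs on $LB$, and let $(x_0,f_1)$ be a corner in $B$. Then
\begin{align}
\osc_Bu^*&\le C\sigma(B)\osc_{LB}u,\label{conj}\\
\osc_B\big(\br VU-v(x_0)u^*-v^*(f_1)u\big)&\le C\sigma(B)\osc_{LB}u\,\osc_{LB}v.\label{wen}
\end{align}
\end{lemma}

\begin{proof}
Write $\sigma=\sigma(B)$. After subtracting constants and rescaling we may assume $|u|,|v|\le1$, and we must bound the left sides by $C\sigma$. Let $\chi$ be the capacitary potential between $2B$ and the complement of $4B$. Let $\Pi_t$ be the set of edges between $\{\chi>t\}$ and $\{\chi\le t\}$. By Cauchy--Schwarz and Lemma \ref{energy},
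\[
\int_0^1\sum_{e\in\Pi_t}c_e(|du|+|dv|)\,dt=\sum_ec_e|d\chi|\,(|du|+|dv|)\le C\sigma.
\]
Each $\Pi_t$ contains a dual circuit around $B$. In the boundary case we keep a crosscut of $\Omega$ contained in this circuit. So there is a dual curve $\gamma$ enclosing $B$ along which $u^*$ and $v^*$ have total variation at most $C\sigma$. The maximum principle gives \eqref{conj}.

For \eqref{wen}, subtract the constant pair $(v(x_0),v^*(f_1))$ from $V$. Then $|v|\le C$, and $|v^*|\le C\sigma$ on $8B$ by \eqref{conj}. Add a constant pair $(C,C\sigma)$ so that $v$ and $v^*$ become positive. By \eqref{conj}, this changes the oscillation of $\Phi=\br VU$ by at most $C\sigma$.

The quantity $\Phi(x,f)-v^*(f)u(x)$ depends only on $f$. Its increment across an edge at $x$ is $v(x)\,du^*-u(x)\,dv^*$. Hence $\Phi$ has oscillation at most $C\sigma$ on the corners of the faces of $\gamma$.

It remains to see that $\Phi$ obeys a maximum principle. At a corner $(x,f)$, let $e$ be the edge leaving $x$ with $f$ on its left. The step along $e$ changes $\Phi$ by $v^*(f)\,du(e)$. The step across $e$ changes it by $-v(x)c_e\,du(e)$. So $\Phi(x,f)$ is a strict convex combination of its values after these two steps. Steps of these two kinds lead from any corner to any other. Therefore an extremum inside $\gamma$ propagates to $\gamma$.
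\end{proof}

\begin{lemma}\label{compact}
Let $U,V$ be pairs on a simply connected, relatively open set $D\subset\overline\Omega$. On each compact subset of $D$,
\[
\osc u^*\le C\sup_D|u|,\qquad\osc\br VU\le C\|V\|\,\|U\|.
\]
For bounded families of pairs, the functions $u$, $u^*$ and $\br VU$ are equicontinuous on compact subsets as $\delta\to0$.
\end{lemma}

\begin{proof}
The bounds follow from Lemma \ref{wente} along a chain of balls. By the same lemma, equicontinuity follows if $\sigma(B)\osc_Bu$ tends to $0$ with the radius of $B$. For boundary balls this is \eqref{bdry}.

Let $B(z,R)$ be an interior ball, let $x,x'\in B(z,r)$, and put $\psi=G_\delta(\cdot,x)-G_\delta(\cdot,x')$. Let $\chi$ be the capacitary potential between $B(z,R/4)$ and the complement of $B(z,R/2)$. Write a bar for the average over the endpoints of an edge. Since $u$ is harmonic,
\[
u(x)-u(x')=\cE(\chi u,\psi)-\cE(u,\chi\psi)=\sum_ec_e\,d\chi\,(\bar u\,d\psi-\bar\psi\,du).
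\]
By Cauchy--Schwarz and Lemma \ref{energy}(ii) and (iii), this is at most
\[
C(r/R)^\alpha\sup|u|\,\frac{\sigma(B(z,R))}{\sigma(B(z,r))}.\qedhere
\]
\end{proof}

Since $F_\delta(y,\cdot)$ is conjugate to $G_\delta(y,\cdot)$, it is bounded when $y$ stays away from the root and from the second variable. It is also bounded for $y$ near the root, by the maximum principle. We refine our subsequence so that $F_\delta$ converges to a function $F$. Applying Lemma \ref{energy}(iii) and \eqref{conj} along a chain of balls whose radii grow geometrically gives, for $f\in\Omega$ and a cut which is straight near $f$,
\begin{equation}\label{log}
|F(y,f)|\le C\log\frac1{|y-f|}\qquad\text{as }y\to f.
\end{equation}

\begin{lemma}\label{unique}
Suppose that two sequences of networks have the same $\cH$-harmonic functions in $\Omega$. After the conductances of the second are multiplied by a constant, they have the same kernels $G$ and $F$, the same limits of pairs, and the same limits of primitives.
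\end{lemma}

\begin{proof}
We use primes for the second sequence. By Lemma \ref{ratio}(ii) with $r\to0$, the ratio $G'(y,w)/G(y,w)$ does not depend on $y$. By symmetry it is constant, and we rescale so that $G'=G$.

The difference $F'(\cdot,f)-F(\cdot,f)$ has no jump. It is $\cH$-harmonic away from $f$, bounded near $\rho$, and zero on $\partial\Omega\setminus\{\rho\}$. By Lemma \ref{harnack}(ii) it also vanishes at $\rho$. By \eqref{log} and Lemma \ref{ratio}(ii), its ratio to $G(\cdot,f)$ is constant. Thus
\[
F'(y,f)=F(y,f)+\lambda(f)G(y,f)
\]
for some function $\lambda$.

Let $u\ge0$ be $\cH$-harmonic near the closure of a small disc. Extend its discrete approximations harmonically outside the disc, with value $0$ on $\partial\Omega$. The extensions are Green potentials of positive measures of bounded mass near the circle. So $u=\int G(y,\cdot)\,\nu(dy)$ in the disc, for a measure $\nu$ on the circle.

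In either sequence we may approximate $u$ by discrete potentials of approximations of $\nu$. By \eqref{conj}, the limit of the conjugates does not depend on the choice of approximations. Hence $u^*=\int F(y,\cdot)\,\nu(dy)$ up to a constant, and $u^{*\prime}=u^*+\lambda u$ up to a constant. By linearity this holds for all $u$. Taking $u=1$ shows that $\lambda$ is constant.

Now take boundary arcs $I=(p,p')$ and $J=(q,q')$ whose endpoints occur in the order $p,q,p',q'$. Then
\[
N'(I,J)=N(I,J)-\lambda,\qquad N'(J,I)=N(J,I)+\lambda.
\]
So \eqref{recip} forces $\lambda=0$. The kernels and the limits of pairs therefore agree.

Let $\Psi$ be the difference of the two limiting primitives of the same limit pairs $V$ and $U$. It is continuous. Let $m$ be a weak limit of the sum of the energy measures of $u$ and $v$ in both sequences. This measure is locally finite in $\Omega$. By \eqref{wen} and the second inequality of Lemma \ref{energy}(ii),
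\[
\osc_B\Psi\le Cm(LB)
\]
for every interior ball $B$. Divide a horizontal band of width $\eta$ in a compact subset of $\Omega$ into squares of side $r$. The sum of the oscillations over all the squares is bounded. So in some row it is $O(r/\eta)$. Letting $r\to0$ and then $\eta\to0$, we see that $\Psi$ is constant along horizontal segments. The same holds for vertical segments, so $\Psi$ is constant.
\end{proof}

The lemma remains true if the second sequence lives in another domain and is transported to $\Omega$ by an orientation-preserving homeomorphism of the closures which matches the roots. Indeed, the boundary properties used for it, namely boundedness, continuity and \eqref{recip}, survive the transport. Crossing probabilities solve Dirichlet problems, so they have the same limits for both sequences. Hence the transported networks satisfy Assumption \ref{cross} on compact subsets of $\Omega$, after $\delta$ is enlarged. This supplies all the interior estimates.

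\section{Height correlations}

In this section we prove that the height correlations converge, and we find their behaviour near the boundary.

\subsection{In the bulk}

Join distinct points $z_1,\dots,z_k$ to $\partial\Omega\setminus\{\rho\}$ by disjoint arcs. Let $D_i\subset\overline\Omega$ be thin, simply connected neighbourhoods of these arcs, with disjoint closures avoiding $\rho$. Let $P_i$ be the space of discrete pairs on $D_i$.

For a black vertex $b$ in $D_i$ and $j\ne i$, choose the cut of $u_b$ to avoid $D_j$, and normalise $u_b^*$ to vanish at a fixed face of $D_j$. Then $(u_b,u_b^*)\in P_j$. Each of its values is, as a function of $b$, an element of $P_i$. This defines $T_{ij}\in P_i\otimes P_j$. Its four entries are $G_\delta$, $F_\delta$ and their conjugates, so they are bounded and equicontinuous.

Given bilinear forms $\mathcal B_i$ on $P_i\times P_i$, define $\Tr_\pi(\mathcal B_1,\dots,\mathcal B_k)$ by contracting $\bigotimes_iT_{i,\pi(i)}$. The form $\mathcal B_i$ acts on the first factor of $T_{i,\pi(i)}$ and the second factor of $T_{\pi^{-1}(i),i}$.

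Let $V$ and $U$ be pairs. The sum of $\pm du(e)K(e,b)V(b)$ along a path of corners, with the signs used for the height, is exactly the increment of $\br VU$. So by \eqref{cum} the joint cumulant of the heights at $z_1,\dots,z_k$ is
\begin{equation}\label{trace}
(-1)^{k-1}\sum_\pi\Tr_\pi(\mathcal B_1,\dots,\mathcal B_k),\qquad\mathcal B_i(V,U)=\br VU(z_i).
\end{equation}

\begin{lemma}\label{tensor}
Suppose that $|\mathcal B_i(V,U)|\le a_i\|V\|\,\|U\|$, with norms taken on a fixed compact subset of $D_i$. Then
\[
|\Tr_\pi(\mathcal B_1,\dots,\mathcal B_k)|\le C\prod_ia_i\prod_i\|T_{i,\pi(i)}\|,
\]
where $\|T_{ij}\|$ is the supremum norm. The same holds for any other elements of $P_i\otimes P_j$ in place of $T_{ij}$.
\end{lemma}

\begin{proof}
Choose a slightly smaller neighbourhood than $D_i$. Let $e_y$ be the probability of leaving it at the vertex $y\in\Omega$, and let $E_y=(e_y,e_y^*)$ with $e_y^*$ vanishing at a fixed face $f_1$. Every pair satisfies
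\begin{equation}\label{poisson}
U=\sum_yu(y)E_y+u^*(f_1)\,(0,1)
\end{equation}
in this neighbourhood. By Lemmas \ref{harnack}(i) and \ref{compact}, the norm of $E_y$ on the compact subset is at most $Ce_y(w)$, for a fixed interior point $w$. So $\sum_y\|E_y\|\le C$. Therefore $\mathcal B_i$, as a linear functional on $P_i\otimes P_i$ with the supremum norm, has norm at most $Ca_i$. Apply these functionals one after another.
\end{proof}

\begin{lemma}\label{forward}
The height cumulants converge. Their limits depend only on the $\cH$-harmonic functions in $\Omega$ and on the root. They are carried to one another by any orientation-preserving homeomorphism of the closed domains which matches these data.
\end{lemma}

\begin{proof}
Apply \eqref{poisson} to the second factor of $T_{ij}$, and group the points $y$ into finitely many sets of small diameter. By equicontinuity and Lemma \ref{compact}, on slightly smaller neighbourhoods $T_{ij}$ is within $\varepsilon$ of a sum of boundedly many products of bounded pairs. Along a subsequence these pairs and their primitives converge. By Lemma \ref{tensor}, every limit point of \eqref{trace} along this subsequence is within $C\varepsilon$ of a finite sum of products of limiting primitives.

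Consider any other subsequence, or any other networks with the same $\cH$-harmonic functions. By Lemma \ref{unique} and the paragraph following it, the limit of $T_{ij}$ is the same. The same limit pairs can be approximated on these networks, and their limiting primitives agree. So the limit points of \eqref{trace} differ by at most $C\varepsilon$, and $\varepsilon$ is arbitrary.
\end{proof}

\subsection{Near the boundary}

From here on, pairs and primitives mean their limits, unless they are called discrete. Let $\mu$ be the limiting exit law from $z_0$. By Lemma \ref{harnack} and the tube estimate, it has no atoms and has full support.

Let $q\in\partial\Omega$. By Lemma \ref{ratio}(ii) there is a function $M_q$, the Martin kernel, with the following property. Any positive function which is $\cH$-harmonic outside $B(q,r)$, vanishes on $\partial\Omega\setminus B(q,r)$ and equals $1$ at $z_0$ is $M_q(1+O(r^\alpha))$, locally uniformly away from $q$. Apply this to Green's functions and to harmonic measures of short arcs. We find that $M_q$ is continuous in $q$, that
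\[
M_q=\lim_{w\to q}G(\cdot,w)/g(w),
\]
and that the exit law from $z$ is $M_q(z)\,\mu(dq)$.

Order $\partial\Omega\setminus\{\rho\}$ anticlockwise, starting from $\rho$. Let $\theta_p(z)=\int_\rho^pM_s(z)\,\mu(ds)$ be the harmonic measure of the arc from $\rho$ to $p$. For $p,q\ne\rho$ put
\[
V_q=(M_q,M_q^*)\ \text{ with }M_q^*(\rho)=0,\qquad U_p=-(\theta_p,\theta_p^*).
\]
Define
\[
k(p,q)=M_q^*(p)\quad(p\ne q),\qquad c(p,q;z)=\br{V_q}{U_p}(z).
\]
The primitive is taken to vanish on the boundary arc that follows both $p$ and $q$. The functions $k$ and $c$ are continuous, by Lemma \ref{compact}. Since $\theta_p$ is an integral of Martin kernels,
\begin{equation}\label{lip}
c(p,q;z)-c(\tilde p,q;z)=-\int_{\tilde p}^p\br{V_q}{V_s}(z)\,\mu(ds).
\end{equation}

\begin{lemma}\label{kernel}
(i) The kernel $k(p,q)$ is positive for $p>q$ and negative for $p<q$. Moreover, $|k(p,q)|\to\infty$ as $p\to q$.

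(ii) As $q\downarrow\rho$,
\[
\frac{k(p,q)}{k(\tilde p,q)}\to1,\qquad\frac{c(p,q;z)}{k(p,q)}\to-\theta_p(z),\qquad\frac{c(q,q;z)}{c(q,q;z_0)}\to M_\rho(z).
\]
\end{lemma}

\begin{proof}
The two descriptions of $F_\delta$ in Section \ref{harm} give
\[
k(p,q)=\lim_{w\to q}\frac{\theta_p(q)-\theta_p(w)}{g(w)},
\]
where $\theta_p(q)$ is $1$ if $q<p$ and $0$ if $q>p$. Up to sign, the numerator is the harmonic measure of the arc between $\rho$ and $p$ which does not contain $q$. Lemma \ref{ratio}(i) shows that the limit is nonzero and has the stated sign.

Let $r$ be a small constant times the distance from $q$ to that arc. If $p\to q$, or if $q\downarrow\rho$, then the arc has harmonic measure at least $c$ from $w_{q,r}$. So Lemma \ref{ratio}(i) gives $|k(p,q)|\ge c/g(w_{q,r})\to\infty$ in both cases.

As $q\downarrow\rho$, the functions $M_q$ are bounded on compact subsets of $\overline\Omega\setminus\{\rho\}$. By Lemma \ref{compact}, on these sets
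\[
V_q=(0,k(p,q))+O(1).
\]
This gives the first limit. It also gives the second, since $\br{(0,1)}{U_p}=-\theta_p$.

Finally, $\theta_q=\mu([\rho,q])(M_\rho+o(1))$ on the same sets. Hence
\[
c(q,q;z)=-k(p,q)\,\mu([\rho,q])\,\big(M_\rho(z)+o(1)\big),
\]
which gives the third limit.
\end{proof}

\begin{lemma}\label{insert}
Let $q_1,\dots,q_m$ be distinct boundary points other than $\rho$, and let $w_i=w_{q_i,\varepsilon}$. As $\varepsilon\to0$,
\begin{align}
\frac{\kappa(w_1,\dots,w_m)}{\prod_ig(w_i)}&\to(-1)^{m-1}\sum_\pi\prod_ik(q_i,q_{\pi(i)})&&(m\ge2),\label{bb}\\
\frac{\kappa(z,w_1,\dots,w_m)}{\prod_ig(w_i)}&\to(-1)^m\sum_\pi\sum_ic(q_i,q_{\pi(i)};z)\prod_{l\ne i}k(q_l,q_{\pi(l)})&&(m\ge1).\label{zb}
\end{align}
\end{lemma}

\begin{proof}
Use \eqref{trace}, with a fixed boundary ball around $q_i$ as the neighbourhood of $w_i$. Join $z$ to the boundary arc that follows all the $q_i$.

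Let $f_i$ be a face touching $\partial\Omega$ at $q_i$, and let $U,V$ be discrete pairs on the ball around $q_i$. Apply \eqref{wen} in $B=B(q_i,2\varepsilon)$ at the corner $(\partial,f_i)$, and then use \eqref{bdry}. This gives
\[
\big|\br VU(w_i)-v^*(f_i)u(w_i)\big|\le C\sigma(B)\,g(w_i)^2\,\|V\|\,\|U\|\le C\varepsilon^\alpha g(w_i)\,\|V\|\,\|U\|.
\]
The form $v^*(f_i)u(w_i)$ has norm at most $Cg(w_i)$. By Lemma \ref{tensor}, we may use it in place of $\mathcal B_i$ for each $i$, with total error $O(\varepsilon^\alpha\prod_ig(w_i))$.

These forms have rank one, so each contraction factorises. Let $\delta\to0$, divide by $\prod_ig(w_i)$, and let $\varepsilon\to0$. Evaluating the second factor of a kernel at $w_j$ leaves the pair $V_{q_j}$. Evaluating its first factor at $f_i$ leaves the pair $U_{q_i}$. So a step $q_i\to q_j$ of a cycle contributes $k(q_i,q_j)$, and two steps $q_i\to z\to q_j$ contribute $c(q_i,q_j;z)$.
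\end{proof}

\section{Conformal invariance and the Gaussian free field}

In this section we recover the walk from the heights and prove the three theorems.

\subsection{Recovering the walk}

\begin{proof}[Proof of Theorem \ref{main}]
Subsequential convergence of the walks was shown after Lemma \ref{harnack}. Lemma \ref{forward} gives convergence of the heights and (i)$\Rightarrow$(ii). Clearly (ii)$\Rightarrow$(iii).

By \eqref{zb} with $m=1$ and Lemma \ref{kernel}(ii),
\begin{equation}\label{martin}
M_\rho(z)=\lim_{q\downarrow\rho}\ \lim_{\varepsilon\to0}\ \frac{\kappa(z,w_{q,\varepsilon})}{\kappa(z_0,w_{q,\varepsilon})}.
\end{equation}
So under (iii) the two limiting walks have the same Martin kernels in every disc. For a continuous boundary function $\phi$, the function $\int\phi(q)M_q\,\mu(dq)$ is then harmonic for both walks and has boundary values $\phi$. Hence their harmonic extensions agree, which is (i).

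Finally, if the heights converge for all domains and roots, then any two subsequential limits of the walks satisfy (iii), so they coincide.
\end{proof}

For distinct boundary points $p,q,r$, put
\[
Q(p,q,r)=k(p,q)\,k(q,r)\,k(r,p).
\]
By Lemma \ref{kernel}(i), $Q(p,q,r)$ and $Q(p,r,q)$ have opposite signs, and these signs depend only on the order of the three points.

\begin{lemma}\label{cocycle}
Let $d(p,q)$ be any function of two distinct boundary points. Suppose that the right side of \eqref{zb}, with $d$ in place of $c(\cdot,\cdot;z)$, vanishes for $m=2$ and $m=3$. Then $d(p,q)=k(p,q)(\zeta(p)-\zeta(q))$ for some function $\zeta$.
\end{lemma}

\begin{proof}
Put $a=d/k$. The case $m=2$ says that $a$ is antisymmetric. The case $m=3$ then reads
\[
\big(Q(p,q,r)-Q(p,r,q)\big)\big(a(p,q)+a(q,r)+a(r,p)\big)=0.
\]
The first factor is nonzero, so $a(p,q)=\zeta(p)-\zeta(q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}(a)]
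Consider two sequences with the same cumulants of orders $2$, $3$ and $4$, and use primes for the second. Let $\ell_\varepsilon(p)=g'(w_{p,\varepsilon})/g(w_{p,\varepsilon})$. By \eqref{bb} with $m=2$, the product $\ell_\varepsilon(p)\ell_\varepsilon(q)$ has a finite positive limit whenever $p\ne q$. Using three points, we see that $\ell_\varepsilon(q)$ itself has such a limit $\ell(q)$.

Multiply $k'(p,q)$ and $c'(p,q;z)$ by $\ell(q)$. This does not affect Lemma \ref{kernel}, and changes \eqref{lip} only by the factor $\ell(q)$. The right sides of \eqref{bb} and \eqref{zb} now agree for the two sequences when $m\le3$.

By \eqref{bb} with $m=2$ and $m=3$, the numbers $Q(p,q,r)$ and $Q(p,r,q)$ have the same product and the same sum as their primed versions. Their signs are known, so $Q=Q'$. Thus $k'/k$ has product $1$ around all cycles of lengths two and three. Hence $k'(p,q)/k(p,q)=A(p)/A(q)$ for a positive function $A$. The first limit in Lemma \ref{kernel}(ii) shows that $A$ is constant. So $k'=k$.

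Fix $z$ and let $d(p,q)=c(p,q;z)-c'(p,q;z)$. By Lemma \ref{cocycle}, $d(p,q)=k(p,q)(\zeta(p)-\zeta(q))$ for $p\ne q$. By \eqref{zb} with $m=1$, $d(q,q)=0$. So \eqref{lip} gives
\[
|d(p,q)|\le C_q\,(\mu+\mu')([p,q])
\]
for $p$ near $q$, where $[p,q]$ is the short arc between them. Since $|k(p,q)|\to\infty$ as $p\to q$,
\[
\zeta(p)-\zeta(q)=o\big((\mu+\mu')([p,q])\big).
\]
If we parametrise the boundary by $\mu+\mu'$, then $\zeta$ has derivative zero at every point. Therefore $\zeta$ is constant and $c=c'$. The second limit in Lemma \ref{kernel}(ii) gives $\theta_p(z)=\theta'_p(z)$ for all $p$ and $z$.
\end{proof}

\subsection{Brownian motion}

\begin{proof}[Proof of Theorem \ref{conf}]
For (i)$\Rightarrow$(ii), Lemma \ref{forward} reduces us to the square grid, where the computation is Kenyon's \cite{K00,K01}. We recall it to fix the constant. On the square grid, discrete harmonic functions converge together with their gradients \cite{CS}. So the limit pairs are the holomorphic functions $U=u+iu^*$, and $\br VU=\operatorname{Im}\int V\,dU$.

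Map $\Omega$ conformally to the upper half plane, with the root at infinity. Then
\[
G(w,z)+iF(w,z)=\frac1{2\pi}\log\frac{z-\bar w}{z-w}.
\]
Write $\xi^{(1)}=\xi$ and $\xi^{(-1)}=\bar\xi$. Formula \eqref{trace} becomes
\[
\kappa(z_1,\dots,z_k)=(-1)^{k-1}\sum_{s\in\{\pm1\}^k}\ \sum_\pi\int^{z_1}\!\!\cdots\int^{z_k}\ \prod_{j=1}^k\frac{s_j}{2\pi i}\,\frac{d\xi_j^{(s_j)}}{\xi_j^{(s_j)}-\xi_{\pi(j)}^{(s_{\pi(j)})}},
\]
with integrals along disjoint paths from the real line. For $k\ge3$ this vanishes, by the classical identity $\sum_\pi\prod_j(x_j-x_{\pi(j)})^{-1}=0$. For $k=2$ it equals
\[
\frac1{2\pi^2}\log\left|\frac{z_1-\bar z_2}{z_1-z_2}\right|=\frac1\pi G^\circ(z_1,z_2).
\]

Clearly (ii)$\Rightarrow$(iii). Assume (iii), and take any subsequential limit of the walks. Let $z_0$ be the centre of a disc. By \eqref{martin}, rotations about $z_0$ permute the Martin kernels of the disc. As in the proof of Theorem \ref{main}, harmonic extension then commutes with these rotations. So the exit law from $z_0$ is uniform. Every $\cH$-harmonic function therefore has the classical mean value property, and the limit is Brownian motion.
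\end{proof}

\subsection{Gaussian limits}

\begin{lemma}\label{cauchy}
Suppose that the cumulants of orders $3$ and $4$ vanish. Then there is an increasing homeomorphism $t:\partial\Omega\setminus\{\rho\}\to\mathbb R$ which carries the exit law from every $z\in\Omega$ to a Cauchy distribution.
\end{lemma}

\begin{proof}
We first identify $k$. By \eqref{bb} with $m=3$, $Q(p,q,r)=-Q(p,r,q)$. So the positive function $-k(p,q)/k(q,p)$ has product $1$ around cycles of lengths two and three. It therefore equals $\beta(q)/\beta(p)$ for some $\beta>0$, and $\Delta(p,q)=\beta(q)/k(p,q)$ is antisymmetric.

Write $\Delta_{ij}=\Delta(q_i,q_j)$. After clearing denominators, the vanishing of \eqref{bb} for $m=4$ reads
\[
\Delta_{12}\Delta_{34}-\Delta_{13}\Delta_{24}+\Delta_{14}\Delta_{23}=0.
\]
Divide by $\Delta_{14}$ and let $q_4\downarrow\rho$. Lemma \ref{kernel}(ii) gives $\Delta_{13}=\Delta_{12}+\Delta_{23}$. Hence
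\[
k(p,q)=\frac{\beta(q)}{t(p)-t(q)}
\]
for a strictly increasing function $t$. Since $k(\cdot,q)=M_q^*$ is continuous away from $q$ and vanishes at $\rho$, the function $t$ is a homeomorphism onto $\mathbb R$. Also $\beta$ is continuous. From now on we use $t$ as the coordinate on the boundary.

Next we identify $c$. By Lemma \ref{cocycle}, $c(p,q;z)=k(p,q)(\zeta(p)-\zeta(q))$. Letting $q\downarrow\rho$ shows that $\zeta(p)=-\theta_p(z)$ up to a constant. Thus
\begin{equation}\label{divided}
c(p,q;z)=-\beta(q)\,\frac{\theta_p(z)-\theta_q(z)}{p-q}.
\end{equation}
Since $c$ is continuous on the diagonal, $\theta_q(z)$ is continuously differentiable in $q$. In particular $\mu(dq)=m(q)\,dq$ with $m$ continuous.

For disjoint bounded intervals $I$ and $J$, the formula for $k$ gives
\[
N(J,I)=-\int_I\int_J\frac{\beta(s)m(s)}{(r-s)^2}\,ds\,dr.
\]
By \eqref{recip}, $\beta m$ is a constant $b$, and $b>0$ because $\mu\ne0$.

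Let $W_q=m(q)V_q=(P_q,P_q^*)$, so that $P_q=\partial_q\theta_q>0$ is the exit density. Differentiate \eqref{divided} in $p$, using \eqref{lip}, and multiply by $m(q)$. For $p\ne q$ we obtain
\[
\br{W_q}{W_p}=b\,\partial_p\,\frac{\theta_p-\theta_q}{p-q}.
\]
Add the same identity with $p$ and $q$ exchanged. By \eqref{prod},
\[
P_pP_q^*+P_qP_p^*=b\,\frac{P_p-P_q}{p-q}.
\]
Fix $z$, and put $R(p)=1/P_p(z)$ and $S(p)=-P_p^*(z)/(bP_p(z))$. Dividing by $P_pP_q$ gives
\[
R(p)-R(q)=(p-q)\big(S(p)+S(q)\big).
\]
Summing this around three points shows that $S$ is affine. So $R$ is a polynomial of degree at most two. A probability density on $\mathbb R$ whose reciprocal is such a polynomial is a Cauchy density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}(b) and (c)]
If $\varphi$ exists, we may assume that it preserves orientation. Lemma \ref{forward} and Theorem \ref{conf} then give the stated limit, whose higher cumulants vanish.

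Conversely, suppose that the cumulants of orders $3$ and $4$ vanish. A Cauchy distribution is the classical harmonic measure seen from a unique point of the upper half plane. So Lemma \ref{cauchy} and a M\"obius map give a function $\varphi:\overline\Omega\to\overline{\mathbb D}$ with the following properties. It maps $\Omega$ into $\mathbb D$, it is a homeomorphism between the boundaries, and it carries the exit law from $z$ to classical harmonic measure from $\varphi(z)$. It is continuous, because the exit law depends continuously on $z$.

For every harmonic polynomial $u$, the function $u\circ\varphi$ is the harmonic extension of its boundary values, so it is $\cH$-harmonic. By local approximation, the same holds for every classical harmonic function $u$ on an open subset of $\mathbb D$.

We claim that no fibre $\varphi^{-1}(a)$ contains a nontrivial continuum. Otherwise, by the tube estimate, the walk from a fixed point $z$ outside the fibre would hit $\{|\varphi-a|\le\eta\}$ before $\partial\Omega$ with probability at least $c$, for every small $\eta$. The function $\log(2/|\varphi-a|)$ is nonnegative and $\cH$-harmonic off the fibre. By the maximum principle, its value at $z$ would be at least $c\log(2/\eta)$ for every small $\eta$, which is impossible.

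Next, $\varphi$ is open. Let $z\in\Omega$ and $a=\varphi(z)$. The fibre of $a$ is compact and totally disconnected. So $z$ has arbitrarily small neighbourhoods $O$ with $\eta:=\dist(a,\varphi(\partial O))>0$. Suppose that $|a'-a|<\eta/2$ and $a'\notin\varphi(\overline O)$. Then $-\log|\varphi-a'|$ is $\cH$-harmonic in $O$ and is larger at $z$ than anywhere on $\partial O$. This contradicts the maximum principle.

By Sto\"ilow's theorem \cite{St}, a continuous open map of a planar domain to the plane with totally disconnected fibres is a homeomorphism followed by a holomorphic map. Our map is proper, and its boundary values show that it has degree one. Hence $\varphi$ is a homeomorphism. By uniqueness in the Dirichlet problem, the $\cH$-harmonic functions are exactly the pullbacks of classical harmonic functions. This proves (b).

For (c), part (b) gives $G^\circ_{\mathbb D}(\varphi(z),\varphi(w))=\pi\lambda^2G^\circ_\Omega(z,w)$. In particular $\lambda>0$. Normalising at $z_0$ and letting $w$ tend to the boundary, we see that the Martin kernels $M_q$ are the classical ones of $\Omega$. So $\varphi$ and $\varphi^2$, which are integrals of these kernels, are classically harmonic. Therefore $\varphi$ is conformal. Hence $\pi\lambda^2=1$, and the limit of the walks in $\Omega$ is Brownian motion.
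\end{proof}

We end with the case of isoradial graphs whose angles are bounded away from $0$ and $\pi/2$. Let $a$ be a smooth function lying between two positive constants, and take $c_e=a(e)\tan\theta_e$, with $a$ evaluated at the midpoint of $e$. Assumption \ref{cross} follows from the heat kernel bounds of \cite{De}. A Taylor expansion shows that the $\cH$-harmonic functions are the solutions of $\operatorname{div}(a\nabla u)=0$. By Theorem \ref{main}, the heights converge for every such $a$, and their limits determine $a$ up to a constant factor.

Suppose that the limit in $\Omega$ is Gaussian. By Theorem \ref{gauss}, both $\varphi$ and $\varphi^2$ solve the equation, so $\nabla\varphi\cdot\nabla\varphi=0$. Then $\varphi$ is conformal, and the equation gives $\nabla a=0$ in $\Omega$. In this family, only the critical weights of \cite{Li} give a Gaussian limit.

\end{document}
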